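\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{T}{Theorem}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{D}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\id}{{\rm id}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\mo}{{\rm m}}
\newcommand{\cy}{{\rm c}}

\begin{document}

\title{Largest monotone subsets of random points\\ and the Brenier map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{abstract}
Ulam's problem asks for the largest increasing subset of $n$ random pairs of real numbers. We determine the first order asymptotics and the limit shape for pairs of vectors of $\R^d$, where ``increasing'' means either monotone or cyclically monotone. When the two vectors are independent, the size is asymptotic to $\sqrt n$ times a distribution-free constant, and the subset converges to the graph of the Brenier map. On a convex domain, pairwise monotonicity alone selects this map.

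For dependent vectors we obtain a variational formula, which extends the theorems of Deuschel and Zeitouni to every dimension. We also prove, in every dimension, their conjecture that the limit shapes persist under conditioning on a monotone subset of any size $k_n\gg\sqrt n$.

\paragraph{keywords} longest increasing subsequence, monotone operators, optimal transport, limit shapes, large deviations

\paragraph{MSC} 60D05, 60F15, 60F10, 49Q22

\section*{Introduction and notation}

Points of $\R^{2d}$ are written $z=(x,y)$ with $x,y\in\R^d$. We write $|A|$ for the Lebesgue measure of a set, $\omega_d$ for that of the unit ball, and $Q=[-\frac12,\frac12]^d$. A finite set $S$ has cardinality $\#S$ and uniform probability measure $m_S$. The symmetric part of a matrix $A$ is $A^s$, and $(p\otimes q)(x,y)=p(x)q(y)$. The symbol $\Rightarrow$ means weak convergence. Throughout, $Z_i=(X_i,Y_i)$, $i\ge1$, are independent points with density $f$, and $\Z_n=\{Z_1,\dots,Z_n\}$.

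\paragraph{Preliminary example}
Let $d=1$, and let $L_n$ be the largest number of points of $\Z_n$ on an increasing curve. If $X_i$ and $Y_i$ are independent, an increasing change of each coordinate makes them uniform. Then $L_n\sim2\sqrt n$, by Hammersley \cite{H}, Logan and Shepp \cite{LS}, and Vershik and Kerov \cite{VK}. For a sufficiently regular density $f$, Deuschel and Zeitouni \cite{DZ1} proved that
\begin{equation}\label{eq:DZ}
\frac{L_n}{\sqrt n}\to 2\sup_{T\ \text{increasing}}\int\sqrt{f(x,T(x))\,T'(x)}\,dx,
\end{equation}
and that the selected points gather along the maximizing curves. In the independent case the maximizer is the increasing map that sends the law of $X_1$ to that of $Y_1$.

They found the same curves under the conditioning $L_n=n$ in \cite{DZ1}, and under upper deviations of order $\sqrt n$ in \cite{DZ2}. The open problems of \cite[Section 4]{DZ2} include the conjecture, credited there to Baxendale, that these curves also appear under the conditioning $L_n\ge k_n$ whenever $k_n/\sqrt n\to\infty$.\\

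For $d\geq2$ an increasing curve has two standard analogues. A set $S\subset\R^{2d}$ is \emph{monotone} if
\[
\langle x-x',y-y'\rangle\ge0\qquad\text{for all }(x,y),(x',y')\in S.
\]
It is \emph{cyclically monotone} if $\sum_i\langle x_i,y_i\rangle\ge\sum_i\langle x_i,y_{\sigma(i)}\rangle$ for every finite family $(x_i,y_i)$ in $S$ and every permutation $\sigma$. The second property says that $S$ is an optimal matching for the quadratic cost. The first only says that no exchange of two partners improves it. We use an index $*\in\{\mo,\cy\}$ for the two notions, and call $L_n^*$ the largest size of a $*$-monotone subset of $\Z_n$.

These subsets are not the chains of a partial order, and no change of coordinates reduces a general product density to the uniform one. We show nevertheless that
\[
L_n^*/\sqrt n\to c_d^*\quad\text{a.s.}
\]
for independent coordinates, where $c_d^*$ does not depend on the two laws. The limit shape is the Brenier plan. For $*=\cy$ this holds for all absolutely continuous laws. For $*=\mo$ we assume some regularity, and the limit shape needs a condition on the support, such as convexity. Here the marginals do not force the answer. For instance, every rotation by an angle at most $\pi/2$ is a monotone map preserving the uniform law on a disc, yet the largest monotone subset follows the identity.

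Several other extensions of Ulam's problem are known. Bollob\'as and Winkler \cite{BW} treat chains for the coordinatewise order, and Bates and Sen \cite{BS} treat convex chains; both lie along curves. Closer to our setting, Arias-Castro, Donoho, Huo and Tovey \cite{ADHT} find the order of magnitude of the largest number of random points on a regular surface. Bachmat \cite{Ba} states that the largest antichain of a random sample in a Lorentzian domain is governed by the volume of a maximal hypersurface, and Elvey Price and Park \cite{EP} obtain the limit shape of uniform random antichains in a cube. Monotone sets are spacelike as well, but they have codimension $d$ in a space of signature $(d,d)$. Kim, McCann and Warren \cite{KMW} discovered that optimal transport maps maximize volume in that geometry. We show that their volume counts random points. To our knowledge, neither a law of large numbers nor a limit shape was known for $L_n^*$ when $d\ge2$, and we know of no earlier proof of the conjecture above, even for $d=1$.

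Section \ref{sec:mon} defines the volume of a monotone set and identifies its maximizers for product densities. Section \ref{sec:asy} states the two general theorems and constructs the constants. Section \ref{sec:ex} applies them to independent coordinates and to locally optimal matchings. It also shows that $\frac14\le c_d^{\cy}\le e$ in all dimensions, whereas $c_d^{\mo}$ grows exponentially. The longer proofs are in Section \ref{sec:prf}.

\section{Monotone sets and optimal transport}\label{sec:mon}

\subsection{Maximal monotone sets and their volume}

We recall some facts from \cite{Mi,R,AA}. Let $\G^{\mo}$ be the class of maximal monotone sets, and $\G^{\cy}$ the subclass of those that are cyclically monotone. The latter are the subdifferentials of proper lower semicontinuous convex functions. Every $*$-monotone set is contained in an element of $\G^*$.

For $\Gamma\in\G^{\mo}$, Minty's theorem says that $(x,y)\mapsto x+y$ is a bijection from $\Gamma$ onto $\R^d$. Its inverse is
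\[
\gamma(u)=(R(u),u-R(u)),
\]
where $R$ and $\id-R$ are monotone and $1$-Lipschitz and have convex fibres. If $\Gamma\in\G^{\cy}$, then $R$ is a gradient.

We give $\G^*$ the topology of locally uniform convergence of $R$. It is separable and metrizable, and it agrees with Kuratowski convergence of sets. By Ascoli's theorem, the elements of $\G^*$ that meet a given compact set form a compact family.

\begin{D}
Let $(\gamma_1,\gamma_2):\R^d\to\Gamma$ be a bi-Lipschitz parametrization of $\Gamma\in\G^{\mo}$. The measure $\vol_\Gamma$ is the image under this map of
\[
\sqrt{\det\,(D\gamma_1^{T}D\gamma_2)^s}\;du .
\]
\end{D}

By the change of variables formula, $\vol_\Gamma$ does not depend on the parametrization. On the graph of a Lipschitz map $T$ it is $\sqrt{\det (DT)^s}\,dx$.

\subsection{The Brenier plan}

\begin{T}[Brenier \cite{Br}, McCann \cite{Mc}]\label{thm:bre}
Two probability densities $p,q$ on $\R^d$ have exactly one coupling carried by a cyclically monotone set.
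\end{T}

This coupling is the \emph{Brenier plan} $\pi_{p,q}$. The inequality in the next lemma, and its pointwise equality case, are the calibration argument of \cite{KMW}. We give a proof because we need it for rough densities.

\begin{Lm}\label{lm:cal}
Let $p,q\ge0$ be integrable Borel functions.
\begin{itemize}
\item[$\mathbf{(i)}$] For every $\Gamma\in\G^{\mo}$, we have $\int\sqrt{p\otimes q}\,d\vol_\Gamma\le(\int p\int q)^{1/2}$. In particular, both marginals of $\vol_\Gamma$ vanish on null sets.
\end{itemize}
Assume now that $\int p=\int q=1$.
\begin{itemize}
\item[$\mathbf{(ii)}$] There is $\Gamma\in\G^{\cy}$ with $\sqrt{p\otimes q}\,\vol_\Gamma=\pi_{p,q}$.
\item[$\mathbf{(iii)}$] Suppose that $\sqrt{p\otimes q}\,\vol_\Gamma$ has mass $1$. If $\Gamma\in\G^{\cy}$, or if $\{p>0\}$ is convex up to a null set, then this measure is $\pi_{p,q}$.
\end{itemize}
\end{Lm}

\begin{proof}
Put $P=DR$, $a=p(R)\det P$ and $b=q(\id-R)\det(I-P)$. By the area formula, almost every fibre of $R$ is countable. Being convex, it has at most one point. So $\Gamma$ has at most one point above almost every $x$, and the first marginal of $\gamma_\#(a\,du)$ is $p\,dx$ restricted to the projection of $\Gamma$. The same holds for $b$, $q$ and the second coordinate.

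If $A^s\ge0$, then $\det A^s\le\det A$. When $A^s>0$, equality forces $A=A^s$. Indeed, both statements reduce to the case $A=I+W$ with $W$ skew, where the eigenvalues have the form $1+i\lambda$. Apply this to $A=P^T(I-P)$, which is symmetric exactly when $P$ is. We get
\[
\sqrt{p\otimes q}\,\vol_\Gamma=\gamma_\#(w\,du),\qquad w\le\sqrt{ab},
\]
and $\mathbf{(i)}$ follows from the Cauchy--Schwarz inequality.

For $\mathbf{(ii)}$, take $\Gamma\in\G^{\cy}$ carrying $\pi_{p,q}$. Then $P$ is symmetric, so $w=\sqrt{ab}$. A measure on $\Gamma$ is determined by either marginal, if that marginal is absolutely continuous. Hence $\gamma_\#(a\,du)=\pi_{p,q}=\gamma_\#(b\,du)$, and $a=b=w$ a.e.

In $\mathbf{(iii)}$, equality gives $a=b=w$ a.e. Thus the measure is a coupling of $p$ and $q$, and $P$ is symmetric a.e.\ on $\{w>0\}$. If $\Gamma\in\G^{\cy}$, Theorem \ref{thm:bre} concludes.

Otherwise, let $\Omega$ be an open convex set equal to $\{p>0\}$ up to a null set. Above almost all of $\Omega$, the set $\Gamma$ is the graph of a monotone map $T$. By \cite{AA}, $T$ is locally of bounded variation in $\Omega$, its distributional derivative has non-negative symmetric part, and $T$ is differentiable a.e. The image of $p\,dx$ under $\id+T$ is $w\,du$. Differentiating $R(x+T(x))=x$ therefore shows that the absolutely continuous part of $DT$ is $P^{-1}-I$, which is symmetric.

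By Alberti's theorem \cite{A}, the singular part of $DT$ has a rank one density $\xi\zeta^T$ with respect to its total variation. The inequality $(\xi\zeta^T)^s\ge0$ forces $\xi$ and $\zeta$ to be parallel. So $DT$ is a symmetric non-negative matrix measure, and $T$ is the gradient of a convex function on $\Omega$. Theorem \ref{thm:bre} applies again.
\end{proof}

\section{Asymptotics of random monotone subsets}\label{sec:asy}

\subsection{General results}

Call a density $f$ \emph{regular} if it is bounded, has compact support, and is continuous at $(x,y)$ whenever $x$ and $y$ both lie outside some fixed null set. A continuous density on a product of two convex bodies is an example. By Lemma \ref{lm:cal}-$\mathbf{(i)}$, the semicontinuous envelopes $f_-\le f\le f_+$ agree $\vol_\Gamma$-a.e.\ for every $\Gamma$. Define
\begin{gather*}
\rho_\Gamma=\sqrt f\,\vol_\Gamma,\qquad J^*(f)=\sup_{\Gamma\in\G^*}\rho_\Gamma(\R^{2d}),\\
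\M^*(f)=\{\rho_\Gamma/J^*(f):\ \Gamma\in\G^*,\ \rho_\Gamma(\R^{2d})=J^*(f)\}.
\end{gather*}
The same lemma shows that $J^*(f)<\infty$. Testing translates of the diagonal shows that $J^*(f)>0$.

The constants $c_d^*,\beta_d^*\in(0,\infty)$ below depend only on $d$ and $*$. The first theorem extends (\ref{eq:DZ}).

\begin{T}\label{thm:lln}
Let $f$ be regular. With probability one,
\[
L_n^*/\sqrt n\to c_d^*\,J^*(f),
\]
and for every sequence of $*$-monotone sets $S_n\subset\Z_n$ with $\#S_n/L_n^*\to1$, all weak cluster points of $(m_{S_n})$ belong to $\M^*(f)$.
\end{T}

In particular $\M^*(f)$ is not empty. The second theorem proves the conjecture recalled in the introduction, in every dimension.

\begin{T}\label{thm:ld}
Let $f$ be regular, and let $k=k_n\le n$ be integers with $k/\sqrt n\to\infty$. Then
\[
\PP(L_n^*\ge k)=\binom nk\frac{\big(\beta_d^*J^*(f)^2+o(1)\big)^k}{k!}.
\]
Moreover, for every weakly open set $O\supset\M^*(f)$ there is $\delta>0$ such that, for large $n$,
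\[
\PP\big(m_S\in O\text{ for all $*$-monotone }S\subset\Z_n\text{ with }\#S\ge k\ \big|\ L_n^*\ge k\big)\ge1-e^{-\delta k}.
\]
\end{T}

The proofs are given in Sections \ref{sec:prf-lln} and \ref{sec:prf-ld}.

\subsection{The local problem}

Both constants come from a problem in $Q\times Q$ with a boundary condition. We begin with a rough bound.

\begin{Lm}\label{lm:rough}
There is $K=K(d)$ such that $k$ independent uniform points of $Q\times Q$ form a monotone set with probability at most $K^k/k!$. Their largest monotone subset has mean size $O(\sqrt k)$, and has size at most $3\sqrt{Kk}$ for all large $k$, a.s.
\end{Lm}

\begin{proof}
The variables $u=x+y$ and $v=x-y$ lie in $2Q$ and have joint density at most $2^{-d}$. Monotonicity reads $|v_i-v_j|\le|u_i-u_j|$.

Fix the $u_i$, and order them along a $1/d$-H\"older curve that fills $2Q$. Then $\sum_i|u_{i+1}-u_i|^d\le C(d)$. For $k\ge2$, the arithmetic-geometric mean inequality bounds the volume of the allowed $(v_1,\dots,v_k)$ by
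\[
2^d\prod_{i<k}\omega_d|u_{i+1}-u_i|^d\le2^d\Big(\frac{\omega_dC(d)}{k-1}\Big)^{k-1}.
\]
Integration over the $u_i$ gives the first claim. A monotone subset of size $j$ then exists with probability at most $\binom kjK^j/j!\le(e^2Kk/j^2)^j$, which gives the other two.
\end{proof}

\begin{D}
A Lipschitz map $T:\R^d\to\R^d$ is \emph{admissible} if $(DT)^s\ge0$ a.e.\ and, when $*=\cy$, $DT$ is symmetric a.e. A subset of $Q\times Q$ is \emph{pinned} if it lies on the graph of an admissible map that equals the identity outside $Q$.
\end{D}

The graph of an admissible map is $*$-monotone. A continuous map patched together from finitely many admissible maps on polyhedral regions is admissible. Let $N_k$ be the size of the largest pinned subset of $k$ independent uniform points of $Q\times Q$, and put $a_k=k!\,\PP(N_k=k)$.

\begin{Lm}\label{lm:loc}
There are $c_d^*,\beta_d^*\in(0,\infty)$ such that $N_k/\sqrt k\to c_d^*$ a.s.\ and $a_k^{1/k}\to\beta_d^*$.
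\end{Lm}

\begin{proof}
Every point close enough to the origin is pinned, so $\E N_1=a_1>0$. Both $\E N_k/\sqrt k$ and $a_k^{1/k}$ are bounded, by Lemma \ref{lm:rough}. Cut $Q$ into $M=j^d$ equal cubes $Q_i$. If a rescaled pinned set is chosen in each $Q_i\times Q_i$, the union of these sets is pinned.

Fix an integer $\ell$ and $t>0$, and take $j=\lfloor(k/t)^{1/(2d)}\rfloor$. The number of points in $Q_i\times Q_i$ converges in law to a Poisson variable $\xi_t$ of mean $t$. Hence
\[
\liminf_k\frac{\E N_k}{\sqrt k}\ge\PP(\xi_t\ge\ell)\frac{\E N_\ell}{\sqrt t}.
\]
The right side is positive. Taking $t=\ell+\ell^{2/3}$ and $\ell\to\infty$ shows that $\E N_k/\sqrt k$ converges. Subsets of pinned sets are pinned, and the largest size of a subset with such a hereditary property satisfies
\[
\PP(|N_k-\E N_k|\ge s)\le2\exp\big(-s^2/(2\E N_k+s)\big),
\]
see \cite{BLM}. The Borel--Cantelli lemma gives the almost sure limit.

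Now take $j=\lceil(k/\ell)^{1/d}\rceil$ and $k'=M\ell$, so that $0\le k'-k=O(k^{1-1/d})$. Placing $\ell$ points in each $Q_i\times Q_i$ gives
\[
a_{k'}\ge\Big(\frac{k'!}{(\ell!)^MM^{k'}}\Big)^2a_\ell^M,
\]
and heredity gives $a_k\ge a_{k'}k!/k'!$. By Stirling's formula,
\[
\liminf_ka_k^{1/k}\ge\Big(\frac{\ell}{e\,(\ell!)^{1/\ell}}\Big)^2a_\ell^{1/\ell}.
\]
The case $\ell=1$ gives positivity, and $\ell\to\infty$ gives convergence.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Independent coordinates}

Let $f=p\otimes q$. Lemma \ref{lm:cal} gives $J^{\mo}(f)=J^{\cy}(f)=1$ and $\M^{\cy}(f)=\{\pi_{p,q}\}$, whether or not $f$ is regular.

\begin{T}\label{thm:ind}
The following holds with probability one.
\begin{itemize}
\item[$\mathbf{(i)}$] For arbitrary densities $p$ and $q$, we have $L_n^{\cy}/\sqrt n\to c_d^{\cy}$. Every sequence of cyclically monotone sets $S_n\subset\Z_n$ with $\#S_n/L_n^{\cy}\to1$ satisfies $m_{S_n}\Rightarrow\pi_{p,q}$.
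\item[$\mathbf{(ii)}$] If $p$ and $q$ are bounded, compactly supported and continuous a.e., then $L_n^{\mo}/\sqrt n\to c_d^{\mo}$. If also $\{p>0\}$ is convex up to a null set, every sequence of monotone sets $S_n\subset\Z_n$ with $\#S_n/L_n^{\mo}\to1$ satisfies $m_{S_n}\Rightarrow\pi_{p,q}$.
\end{itemize}
\end{T}

Part $\mathbf{(ii)}$ follows from Theorem \ref{thm:lln} and Lemma \ref{lm:cal}. Part $\mathbf{(i)}$ is proved in Section \ref{sec:prf-ind}.

The condition on the support in $\mathbf{(ii)}$ cannot be dropped. Let $d=2$, and let $p=q$ be uniform on five equal small discs $D_j$, $j\in\mathbb{Z}/5\mathbb{Z}$, centred at the consecutive vertices of a regular pentagon. Each block $D_j\times D_{j+1}$ receives about $n/25$ points, so it contains a monotone set of size $(c_2^{\mo}/5+o(1))\sqrt n$. Since $\cos(2\pi/5)>0$, the union of these five sets is monotone. It is asymptotically largest, and it stays away from the diagonal, which carries $\pi_{p,p}$.

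\subsection{Size of the constants}

For $f=p\otimes q$, the optimal matching of $X_1,\dots,X_k$ with $Y_1,\dots,Y_k$ is a.s.\ unique, and by symmetry it is a uniform permutation. Thus
\begin{equation}\label{eq:fact}
\PP(\Z_k\text{ is cyclically monotone})=1/k!.
\end{equation}
It follows that $\beta_d^{\cy}=1$. Also $\PP(L_n^{\cy}\ge j)\le(e^2n/j^2)^j$, so for all $p$ and $q$,
\begin{equation}\label{eq:e}
\limsup_nL_n^{\cy}/\sqrt n\le e\quad\text{a.s.}
\end{equation}

\begin{T}\label{thm:cst}
For every $d\geq 1$,
\[
\frac14\le c_d^{\cy}\le e,\qquad \frac{2}{3\sqrt d}\Big(\frac{27}{16}\Big)^{(d-1)/4}\le c_d^{\mo}\le e\sqrt{\beta_d^{\mo}}.
\]
\end{T}

In particular $c_d^{\mo}>c_d^{\cy}$ for $d\ge25$. In high dimension, a cyclically monotone subset of a largest monotone set contains only an exponentially small fraction of its points, although the two problems have the same limit shape.

\begin{proof}
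Take $f$ uniform on $Q\times Q$. The first upper bound is (\ref{eq:e}). The second follows from the same union bound, using Theorem \ref{thm:ld} with $k=n$ in place of (\ref{eq:fact}).

For the lower bound on $c_d^{\cy}$ we adapt the planting proof \cite{MNSZ} of the spread lemma of \cite{ALWZ}. Let $t<1/2$ and $k=\lfloor t\sqrt n\rfloor$. Call a $k$-element set of indices \emph{good} if the corresponding points are cyclically monotone. Let $\N$ count the good sets, so that $\E\N=\binom nk/k!$. Let $\tilde\PP$ be the law conditioned on $\{1,\dots,k\}$ being good. By symmetry,
\[
\tilde\PP(\N\le\tfrac12\E\N)=\E\big[\N\,\mathbf 1_{\{\N\le\E\N/2\}}\big]/\E\N\le\tfrac12.
\]
Let $\N'$ count the good sets with at least $k/2$ indices in $\{1,\dots,k\}$. The points $Z_{k+1},\dots,Z_n$ keep their law under $\tilde\PP$, so (\ref{eq:fact}) gives
\[
\tilde\E\N'\le\sum_{j\ge k/2}\binom kj\binom{n-k}{k-j}\frac1{(k-j)!}\le\E\N\sum_{j\ge k/2}\binom kj\Big(\frac{k^2}n\Big)^j\le(2t)^k\,\E\N.
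\]
Hence $\tilde\PP(\N>\N')\ge\frac12-o(1)$. On this event, $Z_{k+1},\dots,Z_n$ contain a cyclically monotone set of more than $k/2$ points. Theorem \ref{thm:lln} gives $c_d^{\cy}\ge t/2$.

For $c_d^{\mo}$, use the variables $u,v$ of Lemma \ref{lm:rough}. Keep the points with $|v|\le s$, where $M=n\omega_ds^d$ is of order $\sqrt n$. Their mean number is $(1+o(1))M$. Two points violate monotonicity when $|u-u'|<|v-v'|$. The mean number of such pairs among the kept points is at most $\theta M^3/(2^{d+1}n)$, where $\theta=\E|V-V'|^d$ for independent uniform points $V,V'$ of the unit ball. Delete one point from each such pair, and choose $M^2=2^{d+1}n/(3\theta)$. This gives
\[
c_d^{\mo}\ge\frac23\Big(\frac{2^{d+1}}{3\theta}\Big)^{1/2},
\]
because $L_n^{\mo}/\sqrt n$ is uniformly integrable by the tail bound in the proof of Lemma \ref{lm:rough}. The intersection of two unit balls with centres at distance $r$ lies in a ball of radius $\sqrt{1-r^2/4}$. Since $r^2\sqrt{1-r^2/4}\le8/(3\sqrt3)$,
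\[
\theta\le d\int_0^2r^{2d-1}(1-r^2/4)^{d/2}dr\le\frac{4d}3\Big(\frac8{3\sqrt3}\Big)^{d-1},
\]
and the stated bound follows.
\end{proof}

\subsection{Swap-stable matchings}

A matching of $X_1,\dots,X_n$ with $Y_1,\dots,Y_n$ is \emph{swap-stable} if no transposition lowers its quadratic cost. These matchings are the resting states of the swapping algorithms used to approximate optimal transport \cite{P,JLQY}. A matching is swap-stable exactly when its pairs form a monotone set.

Assume all the hypotheses of Theorem \ref{thm:ind}-$\mathbf{(ii)}$, and apply Theorem \ref{thm:ld} with $k=n$ to each of the $n!$ matchings. The expected number of swap-stable matchings is $(\beta_d^{\mo}+o(1))^n$, whatever $p$ and $q$ are. Those whose empirical measure lies outside a given neighbourhood of $\pi_{p,q}$ contribute an exponentially small fraction of this expectation.

\section{Discussion}

We have not computed $c_d^*$ for $d\ge2$, and we do not know whether $c_d^{\mo}>c_d^{\cy}$ already for $d=2$. The count of swap-stable matchings concerns expectations, and the count for a typical sample may be smaller.

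The passage to arbitrary densities in Theorem \ref{thm:ind}-$\mathbf{(i)}$ rests on (\ref{eq:fact}). A bound $C(d)^k/k!$ on the probability that $\Z_k$ is monotone, uniform over all product densities, would remove the regularity assumptions from part $\mathbf{(ii)}$ in the same way.

\section{Proofs}\label{sec:prf}

We fix $*$ and write $c,\beta,J,\M,\G,L_n$ without indices.

\subsection{Packing and covering by cells}

A \emph{cell} is a set $C=\Phi(Q\times Q)$, given together with the affine bijection $\Phi$. A set $S\subset C$ is \emph{pinned in $C$} if $\Phi^{-1}S$ is pinned, and \emph{monotone in $C$} if $\Phi^{-1}S$ is monotone. For a function $h\ge0$ put
\[
w_h^-(C)=\big(|C|\inf_Ch\big)^{1/2},\qquad w_h^+(C)=\big(|C|\sup_Ch\big)^{1/2}.
\]
Both general theorems rest on the following deterministic statement.

\begin{Lm}\label{lm:cells}
Let $\Gamma\in\G$, and let $h\ge0$ be bounded with compact support.
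\begin{itemize}
\item[$\mathbf{(i)}$] Suppose that $h$ is lower semicontinuous and $t<\int\sqrt h\,d\vol_\Gamma$. There are finitely many disjoint cells $C_j$ with $\sum_jw_h^-(C_j)>t$, such that $\bigcup_jS_j$ is $*$-monotone whenever each $S_j$ is pinned in $C_j$.
\item[$\mathbf{(ii)}$] Suppose that $h$ is upper semicontinuous, $t>\int\sqrt h\,d\vol_\Gamma$ and $\alpha>0$. There are an open neighbourhood $\U$ of $\Gamma$ in $\G$ and finitely many cells $C_j$, $C_l'$, each with $w_h^+\le1$, such that
\[
\sum_jw_h^+(C_j)<t,\qquad\sum_lw_h^+(C_l')<\alpha,
\]
and the following holds. For every $\Gamma'\in\U$, the set $\Gamma'\cap\supp h$ is covered by sets $S_j$ pinned in $C_j$ and sets $S_l'$ monotone in $C_l'$, one for each cell.
\end{itemize}
\end{Lm}

\begin{proof}
Three preliminary steps serve for both parts.

\textbf{Removing degenerate directions.} For $\delta\in(0,1)$ define the volume preserving map
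\[
\Theta(x,y)=(1-\delta^2)^{-1/2}(x+\delta y,\ y+\delta x).
\]
If $z,z'$ belong to a monotone set and $(\xi,\zeta)=\Theta(z-z')$, then
\[
\langle\xi,\zeta\rangle\ge\frac{\delta}{1-\delta^2}|z-z'|^2\ge\kappa(|\xi|^2+|\zeta|^2),\qquad\kappa=\frac\delta{(1+\delta)^2}.
\]
By Minty's theorem, $x+\delta y$ takes every value on each $\Gamma'\in\G$. So $\Theta\Gamma'$ is the graph of a $\kappa^{-1}$-Lipschitz map $T_{\Gamma'}$ on $\R^d$, with $(DT_{\Gamma'})^s\ge\kappa I$.

If $\Gamma'=\partial\varphi$, then $y$ is the gradient at $x+\delta y$ of the Moreau envelope of $\varphi$ with parameter $\delta$. Since $y+\delta x=\delta(x+\delta y)+(1-\delta^2)y$, the map $T_{\Gamma'}$ is a gradient. Thus $T_{\Gamma'}$ is admissible in both cases. It depends continuously on $\Gamma'$ for locally uniform convergence, because $\Theta$ preserves Kuratowski convergence and the Lipschitz constant is fixed.

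Parametrize $\Theta\Gamma$ by $\Theta\gamma$. For continuous compactly supported $g$, dominated convergence shows that
\begin{equation}\label{eq:theta}
\int g\,d\vol_{\Theta\Gamma}\quad\text{and}\quad\int g\circ\Theta^{-1}d\vol_{\Theta\Gamma}\quad\text{tend to}\quad\int g\,d\vol_\Gamma\quad\text{as }\delta\to0.
\end{equation}

\textbf{Interpolation.} Given $\eta\in(0,1)$, there is $\varepsilon=\varepsilon(d,\kappa,\eta)\in(0,\eta/2)$ with the following property. Let $U$ be admissible, with $(DU)^s\ge\kappa^2I$, and with $|U-\id|\le\varepsilon$ on $Q$. Then there are admissible maps $U_1,U_2$ such that
\begin{equation}\label{eq:interp}
(U_1,U_2)=(U,\id)\ \text{ on }(1-\eta)Q,\qquad(U_1,U_2)=(\id,U)\ \text{ outside }Q.
\end{equation}
In particular, the graph of $U$ above $(1-\eta)Q$ is pinned.

To see this, take a smooth function $\chi_1$ with values in $[0,1]$, supported in $Q$ and equal to $1$ near $(1-\eta)Q$. Put $\chi_2=1-\chi_1$. If $*=\mo$, set $U_i=\id+\chi_i(U-\id)$. If $*=\cy$, write $U-\id=\nabla\psi$ with $\psi(0)=0$, and set $U_i=\id+\nabla(\chi_i\psi)$; here $|\psi|\le\varepsilon\sqrt d$ on $Q$. In both cases $DU_i$ differs from $\chi_iDU+(1-\chi_i)I$ by at most $C(d,\eta)\varepsilon$. So $(DU_i)^s\ge0$ for small $\varepsilon$.

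\textbf{Charts.} Let $T=T_\Gamma$ be differentiable at $x_0$. Put $A=DT(x_0)$, $H=A^s$ and $B=H^{-1/2}$, so that $\kappa I\le H\le\kappa^{-1}I$. If $*=\cy$, we discard a null set of points $x_0$ and assume $A=H$. The \emph{chart} of radius $r$ at $x_0$ is
\[
\Psi(x,y)=\big(x_0+rBx,\ T(x_0)+rB^{-1}y+r(A-H)Bx\big).
\]
The cell $\Psi(Q\times Q)$ has volume $r^{2d}$. Its \emph{base} $D=x_0+rBQ$ has volume $r^d/\sqrt{\det H}$. For any map $U$, the preimage under $\Psi$ of its graph is the graph of
\[
U^\Psi(x)=r^{-1}B\big[U(x_0+rBx)-T(x_0)\big]-B(A-H)Bx,
\]
and $DU^\Psi=B(DU-A+H)B$. Hence $U^\Psi$ is admissible if and only if $U$ is, and $(DU)^s\ge\kappa I$ implies $(DU^\Psi)^s\ge\kappa^2I$. Moreover $T^\Psi\to\id$ uniformly on $Q$ as $r\to0$.

Let $g\ge0$ be continuous, with compact support in $V\times\R^d$ for an open cube $V$. The function $G(x)=g(x,T(x))\sqrt{\det(DT(x))^s}$ is bounded, and $\int_VG=\int g\,d\vol_{\Theta\Gamma}$. If $x_0$ is a Lebesgue point of $G$ and $r$ is small, then
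\[
\Big|r^dg(z)-\int_DG\Big|\le\eta|D|\qquad\text{for all }z\in\Psi(Q\times Q).
\]
The bases have bounded eccentricity, so Vitali's covering theorem applies. It gives finitely many charts $\Psi_j$ of radii $r_j\le\eta$, with disjoint bases $D_j\subset V$, such that
\begin{gather}
\Big|V\setminus\bigcup_jD_j\Big|\le\eta,\qquad|T^{\Psi_j}-\id|\le\varepsilon/2\ \text{ on }Q,\label{eq:vit1}\\
\sum_jr_j^dg(z_j)=\int g\,d\vol_{\Theta\Gamma}+O(\eta)\quad\text{for all }z_j\in\Psi_j(Q\times Q).\label{eq:vit2}
\end{gather}
Here and below, the constants in $O(\eta)$ may depend on $d,\delta,g,V$, which are fixed before $\eta$.

\textbf{Proof of $\mathbf{(i)}$.} By monotone convergence and (\ref{eq:theta}), choose a continuous $0\le g\le\sqrt h$ and then $\delta$ such that $\int g\,d\vol_{\Theta\Gamma}>t$. Let $C_j$ be the cell defined by $z\mapsto\Psi_j((1-\eta)z)$. These cells are disjoint and $|C_j|^{1/2}=(1-\eta)^dr_j^d$. By (\ref{eq:vit2}), $\sum_jw_h^-(C_j)>t$ for small $\eta$.

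Let $S_j$ be pinned in $C_j$. In the chart $\Psi_j$, replace $U=T^{\Psi_j}$ by the map $U_2$ of (\ref{eq:interp}), which is the identity on $(1-\eta)Q$. Then replace this identity by the rescaled admissible map that carries $S_j$. These changes affect $T$ only in $D_j$. Making them for all $j$ gives an admissible map whose graph contains $\bigcup_jS_j$.

\textbf{Proof of $\mathbf{(ii)}$.} Choose a continuous compactly supported $g_0\ge\sqrt h$ and then $\delta$ such that $g=g_0\circ\Theta^{-1}$ satisfies $\int g\,d\vol_{\Theta\Gamma}<t$. Let $C_j$ be the cell defined by $\Theta^{-1}\Psi_j$. For small $\eta$, we have $\sum_jw_h^+(C_j)<t$ by (\ref{eq:vit2}), and each term is at most $1$.

Let $D_j'$ be the interior of the base $D_j$ shrunk by the factor $1-\eta$ about its centre. The compact set $\overline V\setminus\bigcup_jD_j'$ has measure $O(\eta)$. Cover it by finitely many cubes of a common side $s$, with centres $x_l$ and total volume $O(\eta)$. Put $\Lambda=2+\sqrt d/\kappa$. Let $C_l'$ be the cell defined by
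\[
z\mapsto\Theta^{-1}\big((x_l,T(x_l))+\Lambda sz\big).
\]
Then $|C_l'|^{1/2}=\Lambda^ds^d$, so $\sum_lw_h^+(C_l')=O(\eta)$. Fix $\eta$ so small that this sum is also less than $\min(\alpha,1)$.

Let $\U$ consist of the $\Gamma'\in\G$ such that $|T_{\Gamma'}-T|<s$ on $\overline V$ and $|T_{\Gamma'}^{\Psi_j}-\id|<\varepsilon$ on $Q$ for all $j$. This set is open, and it contains $\Gamma$ by (\ref{eq:vit1}). For $\Gamma'\in\U$, the set $\Theta(\Gamma'\cap\supp h)$ lies in the graph of $T_{\Gamma'}$ above $V$. By the interpolation step, the part of this graph above $D_j'$ is pinned in $\Psi_j(Q\times Q)$. The part above the $l$-th small cube is monotone, and lies in the cube of side $\Lambda s$ centred at $(x_l,T(x_l))$. Applying $\Theta^{-1}$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lln}}\label{sec:prf-lln}

Let $C$ be a cell, and let $\lambda\ge0$ satisfy $\lambda|C|\le1$. Consider a sequence of i.i.d.\ points whose density on $C$ is $\lambda$. Among the first $n$, about $n\lambda|C|$ fall in $C$, and these are independent and uniform. By Lemmas \ref{lm:loc} and \ref{lm:rough}, a.s.\ their largest subset pinned in $C$ has size $(c\sqrt{\lambda|C|}+o(1))\sqrt n$, and their largest subset monotone in $C$ has size at most $(3\sqrt{K\lambda|C|}+o(1))\sqrt n$.

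If $f\ge\lambda$ on $C$, we can couple the two sequences so that these points belong to $\Z_n$. If $f\mathbf 1_F\le\lambda$ on $C$, we can couple them so that these points include $\Z_n\cap F\cap C$.

\textbf{Lower bound.} Apply Lemma \ref{lm:cells}-$\mathbf{(i)}$ with $h=f_-$, and use the first coupling in each cell. Letting $t$ increase to $J$ gives
\begin{equation}\label{eq:low}
\liminf_nL_n/\sqrt n\ge cJ\quad\text{a.s.}
\end{equation}

\textbf{Local upper bound.} We claim that a.s., simultaneously for all closed sets $F$, all convergent sequences $\Gamma_i\to\Gamma$ in $\G$ and all $n_i\to\infty$,
\begin{equation}\label{eq:up}
\limsup_i\frac{\#(\Z_{n_i}\cap\Gamma_i\cap F)}{\sqrt{n_i}}\le c\,\rho_\Gamma(F).
\end{equation}
First let $F$ be a finite union of closed dyadic cubes, and let $t$ be rational. Suppose that $\rho_\Gamma(F)<t$. Choose $t'>\rho_\Gamma(F)$ and $\alpha>0$ with $ct'+3\sqrt K\alpha<ct$. Apply Lemma \ref{lm:cells}-$\mathbf{(ii)}$ to $h=f_+\mathbf 1_F$, $t'$ and $\alpha$, and use the second coupling in each cell. We get a neighbourhood $\U$ of $\Gamma$ such that
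\[
\limsup_n\ n^{-1/2}\sup_{\Gamma'\in\U}\#(\Z_n\cap\Gamma'\cap F)\le ct\quad\text{a.s.}
\]
Since $\G$ is separable and metrizable, countably many of these neighbourhoods cover $\{\Gamma:\rho_\Gamma(F)<t\}$. There are countably many pairs $(F,t)$, so (\ref{eq:up}) holds for all such $F$ outside a single null event. For a general closed $F$, the compact set $F\cap\supp f$ is a decreasing intersection of such unions. This proves the claim.

\textbf{Conclusion.} Let $S_n\subset\Z_n$ be $*$-monotone with $\#S_n/L_n\to1$, and choose $\Gamma_n\in\G$ containing $S_n$. The $\Gamma_n$ meet $\supp f$, so every subsequence has a further subsequence along which $\Gamma_n$ converges to some $\Gamma$. Along it, (\ref{eq:low}) and (\ref{eq:up}) give
\[
cJ\le\liminf\frac{\#S_n}{\sqrt n}\le\limsup\frac{\#S_n}{\sqrt n}\le c\,\rho_\Gamma(\R^{2d})\le cJ.
\]
Thus $L_n/\sqrt n\to cJ$ and $\rho_\Gamma/J\in\M$. Now (\ref{eq:up}) gives $\limsup m_{S_n}(F)\le\rho_\Gamma(F)/J$ for all closed $F$. By the portmanteau theorem, $m_{S_n}\Rightarrow\rho_\Gamma/J$ along the subsequence. \qed

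\subsection{Proof of Theorem \ref{thm:ld}}\label{sec:prf-ld}

Let $\Pi_k$ be the probability that $\Z_k$ is $*$-monotone. Let $\Pi_k'$ be the probability that $\Z_k$ is $*$-monotone and $m_{\Z_k}\notin O$. We first show that
\begin{equation}\label{eq:rate}
(k!\,\Pi_k)^{1/k}\to\beta J^2,\qquad\limsup_k(k!\,\Pi_k')^{1/k}<\beta J^2.
\end{equation}

\textbf{Lower bound.} Let $0<t<J$ and $0<\beta'<\beta$. Take cells $C_1,\dots,C_M$ from Lemma \ref{lm:cells}-$\mathbf{(i)}$ with $h=f_-$, and put $w_j=w_h^-(C_j)$. Consider the event that each $C_j$ contains exactly $k_j$ points and that these are pinned in it. Summing over $k_1+\dots+k_M=k$ gives
\[
k!\,\Pi_k\ge\sum\binom k{k_1,\dots,k_M}^2\prod_jw_j^{2k_j}a_{k_j}.
\]
There is $\theta>0$ with $a_i\ge\theta\beta'^{\,i}$ for all $i$. By the Cauchy--Schwarz inequality and the multinomial formula, the sum is at least $\theta^M\beta'^{\,k}(k+1)^{-M}t^{2k}$. Hence $\liminf(k!\,\Pi_k)^{1/k}\ge\beta J^2$.

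\textbf{Upper bound.} For open $\U\subset\G$, let $E_k(\U)$ be the set of $k$-tuples contained in some element of $\U$. This set is $\sigma$-compact, hence measurable. Let $h$ be as in Lemma \ref{lm:cells}-$\mathbf{(ii)}$, and let $t>\int\sqrt h\,d\vol_\Gamma$. We claim that $\Gamma$ has a neighbourhood $\U$ with
\begin{equation}\label{eq:ann}
k!\int_{E_k(\U)}\prod_{i=1}^kh(z_i)\,dz_1\cdots dz_k=O\big((\beta t^2)^k\big).
\end{equation}

Choose $t'>\int\sqrt h\,d\vol_\Gamma$, $\beta''>\beta$ and $\alpha>0$ with $\sqrt{\beta''}\,t'+\sqrt K\alpha<\sqrt\beta\,t$, and apply the lemma with $t'$ and $\alpha$. List the weights $w_h^+$ of all the cells as $w_1,\dots,w_M$. If the integrand is non-zero, the points can be assigned to the cells so that each group is pinned or monotone, according to the kind of its cell. The left side of (\ref{eq:ann}) is therefore at most
\[
\sum\binom k{k_1,\dots,k_M}^2\prod_jw_j^{2k_j}b_j(k_j).
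\]
Here $b_j(i)=a_i=O(\beta''^{\,i})$ for cells of the first kind, and $b_j(i)=K^i$ for the others. A sum of squares of non-negative numbers is at most the square of their sum. So this is $O\big((\sqrt{\beta''}\,t'+\sqrt K\alpha)^{2k}\big)$, which proves (\ref{eq:ann}).

Let $\G_f$ be the compact family of the $\Gamma\in\G$ that meet $\supp f$. Apply (\ref{eq:ann}) with $h=f_+$ and any $t>J$, and extract a finite cover of $\G_f$. This proves the first part of (\ref{eq:rate}).

Let $\mathcal F$ be the compact set of probability measures on $\supp f$ that are not in $O$. For every $(\Gamma,m)\in\G_f\times\mathcal F$ there is a bounded continuous $\psi$ such that
\[
\int\psi\,dm>0,\qquad\int e^\psi d\rho_\Gamma<J.
\]
Indeed, if $\rho_\Gamma(\R^{2d})<J$, a small positive constant works. Otherwise $\rho_\Gamma/J$ lies in $\M$ and so differs from $m$. We then take a small positive multiple of a function with positive integral for $m$ and negative integral for $\rho_\Gamma$.

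Apply (\ref{eq:ann}) with $h=f_+e^{2\psi}$ and some $t<J$. If the empirical measure of $(z_i)$ lies in the open set $W=\{m':\int\psi\,dm'>0\}$, then $\prod_if(z_i)\le\prod_ih(z_i)$. Finitely many sets $\U\times W$ cover $\G_f\times\mathcal F$. This proves the second part of (\ref{eq:rate}).

\textbf{Subsets of a larger sample.} Let $\N$ count the $*$-monotone subsets of $\Z_n$ of size $k=k_n$, so that $\E\N=\binom nk\Pi_k$. By (\ref{eq:rate}), there is $K'$ with $\Pi_i\le K'^{\,i}/i!$ for all $i$. If two subsets are $*$-monotone, so is the part of the second outside the first, and that part is independent of the first. Therefore
\[
\frac{\E\N^2}{\E\N}\le\sum_{i=0}^k\binom ki\binom{n-k}i\Pi_i\le\sum_{i\ge0}\frac{(K'kn)^i}{(i!)^3}\le\exp\big(3(K'kn)^{1/3}\big)=e^{o(k)},
\]
because $n=o(k^2)$. Since $(\E\N)^2/\E\N^2\le\PP(\N>0)\le\E\N$, we obtain
\[
\PP(L_n\ge k)=e^{o(k)}\binom nk\frac{(\beta J^2)^k}{k!},
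\]
which is the first assertion.

Finally, choose $0<b<\beta J^2$ with $\Pi_j'\le b^j/j!$ for large $j$. For large $n$, the probability that some $*$-monotone $S\subset\Z_n$ has $\#S\ge k$ and $m_S\notin O$ is at most
\[
\sum_{j\ge k}\binom nj\frac{b^j}{j!}\le2\binom nk\frac{b^k}{k!},
\]
since the ratio of consecutive terms is at most $bn/k^2\le\frac12$. Dividing by $\PP(L_n\ge k)$ gives the second assertion. \qed

\subsection{Proof of Theorem \ref{thm:ind}-$\mathbf{(i)}$}\label{sec:prf-ind}

Here $*=\cy$, $J=1$ and $\M=\{\pi_{p,q}\}$. Given $\varepsilon>0$, take continuous compactly supported probability densities $p',q'$ within $\varepsilon$ of $p,q$ in $L^1$. Couple $X_i$ with a variable $X_i'$ of density $p'$ so that $\PP(X_i\ne X_i')\le\varepsilon$. Independently, do the same for $Y_i$. Put $Z_i'=(X_i',Y_i')$.

Conditionally on $X_i\ne X_i'$, each of $Z_i$ and $Z_i'$ still has a product density. The same is true conditionally on $Y_i\ne Y_i'$. Apply (\ref{eq:e}) to these subsamples. Almost surely, every cyclically monotone subset of either sample contains at most $(2e\sqrt\varepsilon+o(1))\sqrt n$ indices $i\le n$ with $Z_i\ne Z_i'$.

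The density $p'\otimes q'$ is regular, so (\ref{eq:low}) and (\ref{eq:up}) hold for the $Z_i'$, with $\rho_\Gamma'=\sqrt{p'\otimes q'}\,\vol_\Gamma$. We have
\[
\sqrt{p'\otimes q'}\le\sqrt{p\otimes q}+\sqrt{|p-p'|\otimes q'}+\sqrt{p\otimes|q-q'|},
\]
so Lemma \ref{lm:cal}-$\mathbf{(i)}$ gives $\rho_\Gamma'(F)\le\rho_\Gamma(F)+2\sqrt\varepsilon$ for all $\Gamma$ and $F$. Letting $\varepsilon\to0$ along a sequence proves (\ref{eq:low}) and (\ref{eq:up}) for the $Z_i$.

Fix one $\varepsilon$ with $2e\sqrt\varepsilon<c$. If $\#S_n/L_n\to1$, then for large $n$ the set $S_n$ contains a point $Z_i=Z_i'$. So it meets the compact support of $p'\otimes q'$. The concluding step of Section \ref{sec:prf-lln} now applies unchanged, and gives $L_n/\sqrt n\to c$ and $m_{S_n}\Rightarrow\pi_{p,q}$. \qed

\end{document}
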